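# Hurwitz numbers and the n-point function: a positive closed formula and uniform large-genus asymptotics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the all-genus generating function of connected single Hurwitz numbers, for any ramification profile, is the Dirichlet measure of a permutohedron times an elementary factor. In a scaling limit, the Witten–Kontsevich $n$-point function becomes a Gaussian integral over a permutohedron, which solves the recursion of Liu and Xu. From the formula we obtain an explicit asymptotic equivalent for every single Hurwitz number as the genus tends to infinity, uniformly in the degree and the profile. This includes the open case of genus proportional to the degree. We also obtain the large-genus asymptotics of the $n$-point function, uniformly in $n$ and in its positive arguments.

## 1. Introduction

Let $\mu=(\mu_1,\dots,\mu_n)$ be positive integers with sum $d$, and put $m=2g-2+d+n$. Fix a permutation of cycle type $\mu$. Let $N_g(\mu)$ be the number of ways to write it as an ordered product of $m$ transpositions that generate a transitive subgroup of $S_d$. Up to normalization, this counts connected genus $g$ covers of the sphere with profile $\mu$ over $\infty$ and $m$ simple branch points. The classical Hurwitz numbers are $H_{g,d}=N_g(1^d)/d!$.

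Define $a_g(\mu)$ and $A_\mu(u)$ by
$$
N_g(\mu)=m!\,d^{2g+n-3}\,a_g(\mu)\prod_i\frac{\mu_i^{\mu_i}}{(\mu_i-1)!},\qquad A_\mu(u)=\sum_{g\ge0}a_g(\mu)u^{2g}.\tag{1}
$$
The ELSV formula [ELSV] states that, for $2g-2+n>0$,
$$
d^{2g+n-3}a_g(\mu)=\int_{\overline{\mathcal M}_{g,n}}\frac{1-\lambda_1+\dots+(-1)^g\lambda_g}{\prod_i(1-\mu_i\psi_i)}.\tag{2}
$$
In genus zero, $a_0(\mu)=1$ for all $n$. The part of (2) of top degree $3g-3+n$ is $F_g(\mu)$, where
$$
F_g(x)=\sum_{k_1,\dots,k_n}\langle\tau_{k_1}\cdots\tau_{k_n}\rangle_g\prod_i x_i^{k_i}.
$$
The sum $F=\sum_gF_g$ is the *$n$-point function*. We write $|x|=\sum x_i$ and use the convention $F_0(x)=|x|^{n-3}$ also for $n\le2$.

### 1.1. What was known

**Exact formulas.** Product formulas for Hurwitz numbers are known in genus zero [Hu], and for the all-genus series when $n=1$ [Ja]. For general $\mu$ there are character sums and operator formulas [O1], from which the connected part is extracted by inclusion–exclusion.

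For $F$, Liu and Xu [LX] extended the two-point formula of Dijkgraaf and the three-point formula of Zagier by a recursion, and by a sum over weighted binary trees. Other formulas are due to Okounkov [O2], Brézin–Hikami [BH], Bertola–Dubrovin–Yang [BDY] and Buryak [Bu]; see also [AHS]. These involve signed sums or oscillatory integrals, which are hard to estimate when $n$ is large.

**Asymptotics of Hurwitz numbers.**

- The asymptotics are known for fixed degree, and for $H_{g,d}$ at fixed genus; see [DYZ, ALR].
- Louf and Teyssier [LT] proved $N_g(\mu)\sim\frac2{d!}\binom d2^m$ when $2g/d-\log d\to\infty$. Their theorem also covers double Hurwitz numbers.
- For $g$ proportional to $d$, Chapuy, Louf and Walsh [CLW] estimated the *disconnected* count for $\mu=1^d$, up to subexponential factors.

To my knowledge, not even the exponential growth rate of the connected numbers $H_{g,d}$ was known in the last regime.

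**Asymptotics of intersection numbers.** Aggarwal [Ag] found the asymptotics of $\psi$-intersection numbers for $n=o(\sqrt g)$. Guo, Yang and Zagier [GYZ] removed the restriction on $n$ when no exponent is zero. Their estimate in the presence of zeros gives an equivalent for $O(\sqrt g)$ zeros, but not when the number of zeros is proportional to $g$. For the Weil–Petersson volumes $V_{g,n}$, asymptotics uniform in $n$ were recently obtained in [W+].

### 1.2. The closed formula

For $I\subseteq[n]=\{1,\dots,n\}$ write $w_I=\sum_{i\in I}w_i$. On a hyperplane $w_{[n]}=\text{const}$ we use the measure $dw=dw_1\cdots dw_{n-1}$. For $u>0$ put
$$
S(u)=\frac{\sinh(u/2)}{u/2},\qquad c(u)=\frac u2\coth\frac u2-1.
$$
Consider the generalized permutohedron
$$
\mathcal P_\mu(u)=\Big\{w\in\mathbb R^n:\ w_{[n]}=1,\quad w_I\ge\frac{e^{u\mu_I/d}-1}{e^u-1}\ \text{ for all }I\Big\}
$$
and its Dirichlet measure
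$$
Q_\mu(u)=(d-1)!\int_{\mathcal P_\mu(u)}\prod_i\frac{w_i^{\mu_i-1}}{(\mu_i-1)!}\,dw .
$$
Let $b=b_u$ be the continuous function on $\mathbb T=\mathbb R/\mathbb Z$ given by
$$
b(s)=1+u\Big(s-\frac12\Big)-\frac{ue^{us}}{e^u-1}\qquad(0\le s\le1).
$$

**Theorem 1.** *For every $\mu$ and every $t>0$, with $u=td$,*
$$
\sum_{g\ge0}N_g(\mu)\frac{t^m}{m!}=\frac{(2\sinh(u/2))^{d-1}}{d!}\,Q_\mu(u).\tag{3}
$$
*Equivalently,*
$$
A_\mu(u)=\frac1{S(u)}\int_{\mathbb T^n}\exp\Big(\max_{\xi\in\mathbb T}\sum_i\mu_i\,b_u(s_i-\xi)\Big)\,ds.\tag{4}
$$

For $\mu=1^d$, the generating function of the classical Hurwitz numbers is thus an elementary factor times the *volume* of the convex hull of the permutations of $(1,e^t,\dots,e^{(d-1)t})$.

Let $\|s\|$ denote the distance from $s$ to $\mathbb Z$. For $x\in\mathbb R_{>0}^n$ put
$$
Z(x)=\{v:\ v_{[n]}=0,\ \ v_I\ge-\tfrac12x_Ix_{[n]\setminus I}\text{ for all }I\}.
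$$

**Corollary 2.** *For all $x\in\mathbb R_{>0}^n$ and $g\ge 0$,*
$$
F(x)=\frac{e^{|x|^3/24}}{|x|\,x_1\cdots x_n}\int_{Z(x)}\exp\Big(-\sum_i\frac{v_i^2}{2x_i}\Big)dv,\tag{5}
$$
$$
F_g(x)=\frac{|x|^{2g+n-3}}{g!}\int_{\mathbb T^n}\Big(\frac{|x|}{24}-\frac12\min_{\xi\in\mathbb T}\sum_ix_i\|s_i-\xi\|^2\Big)^g ds.\tag{6}
$$

### 1.3. Uniform asymptotics

Put $y_-=u/(e^u-1)$ and $y_+=y_-+u$. For $k\ge1$ define
$$
q_k(u)=\frac{k^k}{(k-1)!}\int_{y_-}^{y_+}y^{k-1}e^{-ky}\,dy,\qquad r_k(u)=\frac{uq_k'(u)}{q_k(u)}.
$$
Both lie in $(0,1)$. Given $\mu$, put
$$
\kappa(u)=(d-1)c(u)-\sum_i(1-r_{\mu_i}),\qquad V(u)=u\kappa'(u),\qquad \sigma(u)^2=\sum_i\mu_i(1-r_{\mu_i}).
$$

**Theorem 3.** *There is an absolute constant $g_0$ such that, for $g>g_0$ and $d\ge2$, the equation $\kappa(u)=2g$ has a unique solution $u>0$. At this solution, as $g\to\infty$,*
$$
N_g(\mu)=(1+o(1))\,\frac{m!}{d!}\Big(\frac du\Big)^m\Big(2\sinh\frac u2\Big)^{d-1}\sqrt{\frac{2\sigma^2}{\pi d\,V}}\ \prod_{i=1}^nq_{\mu_i}(u).
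$$
*The $o(1)$ is uniform over all $d\ge2$ and all partitions $\mu$ of $d$.*

No relation between $g$, $d$, $n$ and the parts $\mu_i$ is assumed. For the classical numbers the answer is elementary. Put $\gamma(u)=c(u)-1+S(u)^{-2}$. This is an increasing bijection of $(0,\infty)$.

**Corollary 4.** *Let $g\to\infty$ with $g=o(d^2)$, for example with $g/d$ tending to a positive constant. Define $u$ by $\gamma(u)=2g/d$. Then, with $S=S(u)$ and $c=c(u)$,*
$$
H_{g,d}\sim\frac{(2g+2d-2)!\;d^{2g-7/2}}{\sqrt{2\pi^3}}\cdot\frac1S\sqrt{\frac{u(1-S^{-2})}{\gamma'(u)}}\cdot\frac{(S^2e^{1-c})^d}{u^{2g}}.
$$

For the $n$-point function we may assume $|x|=1$, by homogeneity. The answer is a product of copies of the series that occurs in Dijkgraaf's two-point function,
$$
\zeta(a)=\int_0^1e^{as(1-s)/2}ds=\sum_{k\ge0}\frac{k!}{(2k+1)!}\Big(\frac a2\Big)^k.
$$
Put
$$
K(\beta)=\frac\beta{12}-\sum_i\Big(1-\frac1{\zeta(\beta x_i)}\Big),\qquad \eta(\beta)=\sum_ix_i\Big(1-\frac1{\zeta(\beta x_i)}\Big).
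$$

**Corollary 5.** *For $g>g_0$, the equation $K(\beta)=2g$ has a unique solution $\beta>0$. As $g\to\infty$, uniformly over all $n\geq 1$ and all $x\in\mathbb R^n_{>0}$ with $|x|=1$,*
$$
F_g(x)=(1+o(1))\,\frac1\pi\sqrt{\frac{\eta(\beta)}{2K'(\beta)}}\ \beta^{-g}e^{-\beta/12}\prod_{i=1}^n\zeta(\beta x_i).
$$

Corollary 5 concerns the values of $F_g$, so it complements the coefficientwise results of [Ag, GYZ]. We do not obtain a rate for the $o(1)$ terms.

### 1.4. Method

The proof of (3) starts from a finite-dimensional version of Okounkov's operator formalism [O1]. The inclusion–exclusion for connectedness becomes an Euler characteristic of Brianchon–Gram type, which is always $0$ or $1$.

The permutohedron was suggested by Buryak's formula [Bu], whose sum over permutations resembles Brion's formula for the Fourier transform of a polytope. The passage from Hurwitz numbers to $F$ is the scaling limit of Okounkov and Pandharipande [OP].

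For the asymptotics, we observe that the integral in (4) is the integral of a maximized likelihood, known in information theory as a Shtarkov integral. For a fixed regular model, its asymptotics are governed by the Fisher information [Ri]. Our models vary with $\mu$ and $u$, so we prove the required uniform statement directly. We use ideas from local asymptotic normality [IH], and a change of measure like that of Dieker and Yakir [DY].

The ELSV formula is used only for Corollaries 2 and 5. Throughout, $\lesssim$ and $\asymp$ involve absolute constants.

## 2. Proof of the permutohedron formula (3)

Write $\mathcal N_\mu(t)$ for the left side of (3).

**Step 1: a determinant.** Let $C_\lambda$ be the sum of the contents of the boxes of a partition $\lambda$, and let $s_\lambda(p)$ be the Schur function written in power sums. By the Frobenius formula,
$$
\mathcal Z=\sum_\lambda z^{|\lambda|}\frac{\dim\lambda}{|\lambda|!}\,e^{tC_\lambda}s_\lambda(p)
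$$
is the exponential generating function of all tuples of transpositions, with $p$ recording the cycle type of the product. Its logarithm counts the transitive tuples.

Take commuting variables $\varepsilon_1,\dots,\varepsilon_n$ with $\varepsilon_i^2=0$, and set $p_k=k\sum_{i:\mu_i=k}\varepsilon_i$. The coefficient of $\varepsilon_1\cdots\varepsilon_n$ in $p_\nu$ vanishes unless $\nu=\mu$. For $\nu=\mu$ it is the order of the centralizer of a permutation of type $\mu$. Hence
$$
[\varepsilon_1\cdots\varepsilon_n]\log\mathcal Z=z^d\mathcal N_\mu(t).
$$
Under this substitution, the complete symmetric functions have generating series $\prod_i(1+\varepsilon_ix^{\mu_i})$, and $s_\lambda=0$ for $|\lambda|>d$.

On the space with basis $(e_j)_{j\ge-d}$ define
$$
Xe_j=e^{t(j+1)}e_{j+1},\qquad Ye_j=e_{j-1},
$$
where $e_{-d-1}=0$. Let $\Pi$ be the projection onto the span of $e_{-d},\dots,e_{-1}$.

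We apply the Jacobi–Trudi formula to the index sets $\{-i\}_{i\le d}$ and $\{\lambda_i-i\}_{i\le d}$. The minor of $\prod_i(1+\varepsilon_iX^{\mu_i})$ from the first set to the second is $e^{tC_\lambda}s_\lambda$. The minor of $e^{zY}$ from the second set to the first is $z^{|\lambda|}\dim\lambda/|\lambda|!$. Moreover, $e^{-zY}$ preserves the range of $\Pi$ and has determinant $1$ there. The Cauchy–Binet formula therefore gives
$$
\mathcal Z=\det(\Pi M\Pi),\qquad M=e^{zY}\prod_i(1+\varepsilon_iX^{\mu_i})\,e^{-zY},
$$
where the determinant is taken on the range of $\Pi$.

We have $\partial_zM=YM-MY$. Also $Y\Pi=\Pi Y\Pi$ and $\Pi Y=\Pi Y\Pi+e_{-1}e_0^*$. Only the rank-one term survives in the logarithmic derivative of the determinant:
$$
\partial_z\log\mathcal Z=e_0^*\,M\,(\Pi M\Pi)^{-1}e_{-1}.
$$
Expand the inverse in powers of $M-1$, take the coefficient of $\varepsilon_1\cdots\varepsilon_n$, and set $z=1$. With $B=e^YXe^{-Y}$, we get
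$$
d\,\mathcal N_\mu(t)=\sum_{\emptyset=I_0\subsetneq I_1\subsetneq\dots\subsetneq I_k=[n]}(-1)^{k-1}\,e_0^*\,B^{m_k-m_{k-1}}\,\Pi\cdots\Pi\, B^{m_1-m_0}\,e_{-1},\tag{7}
$$
where $m_j=\mu_{I_j}$.

**Step 2: each term is a probability.** Any word in $X$ and $Y$ that contributes to (7) has $d$ letters $X$ and $d-1$ letters $Y$. It therefore never reaches an index below $-d$. So we may let the indices range over all of $\mathbb Z$, where $X$ is invertible and $YX=e^tXY$. Then
$$
B^{m_j-m_{j-1}}=X^{m_j}e^{\delta_jY}X^{-m_{j-1}},\qquad \delta_j=e^{tm_j}-e^{tm_{j-1}}.
$$
The operator $X^{-m_j}\Pi X^{m_j}$ projects onto the indices less than $-m_j$, and $X^de_{-d}=e^{-t\binom d2}e_0$. Hence the matrix element in (7) equals
$$
e^{-t\binom d2}\sum_{\substack{l_1+\dots+l_k=d-1\\ l_1+\dots+l_j\ge m_j\ (j<k)}}\ \prod_j\frac{\delta_j^{l_j}}{l_j!}.\tag{8}
$$

Put $\rho(a)=(e^{ta}-1)/(e^u-1)$. Let $\theta_{(1)}<\dots<\theta_{(d-1)}$ be the order statistics of $d-1$ independent uniform points in $[0,1]$. By the multinomial law, (8) equals
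$$
\frac{(2\sinh(u/2))^{d-1}}{(d-1)!}\ \mathbb P\big(\theta_{(m_j)}<\rho(m_j)\text{ for }1\le j<k\big).
$$

Let $W$ have the Dirichlet distribution with parameters $\mu$. By the aggregation property of this distribution, $(W_{I_j})_{1\le j<k}$ has the same law as $(\theta_{(m_j)})_{1\le j<k}$, for every chain. So all terms of (7) can be evaluated with the same random vector $W$. Define
$$
\mathcal V=\{I:\ \emptyset\ne I\subsetneq[n],\ \ W_I<\rho(\mu_I)\}.
$$
Then
$$
\mathcal N_\mu(t)=\frac{(2\sinh(u/2))^{d-1}}{d!}\ \mathbb E\sum_{\mathcal C}(-1)^{|\mathcal C|},\tag{9}
$$
where $\mathcal C$ runs over the chains in the poset $\mathcal V$, including the empty chain.

**Step 3: the signs cancel.** If $\mathcal V$ is empty, that is, if $W\in\mathcal P_\mu(u)$, the sum in (9) is $1$.

Suppose that $\mathcal V$ is nonempty. Since $\rho$ is convex, the function $f(I)=\rho(\mu_I)-W_I$ is supermodular. It vanishes at $\emptyset$ and at $[n]$, so $\mathcal V=\{f>0\}$. Let $I^*$ maximize $f$. For $I\in\mathcal V$,
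$$
f(I\cup I^*)\ge f(I)+f(I^*)-f(I\cap I^*)\ge f(I)>0.
$$
Thus $I\mapsto I\cup I^*$ is an order-preserving map from $\mathcal V$ to itself, and $I\subseteq I\cup I^*\supseteq I^*$.

Pointwise comparable order-preserving maps induce homotopic maps of order complexes [Qu, §1]. So the order complex of $\mathcal V$ is contractible. The sum in (9) is one minus its Euler characteristic, which is $0$.

The expectation in (9) is therefore $\mathbb P(W\in\mathcal P_\mu(u))=Q_\mu(u)$. This proves (3). ∎

*Example.* For $\mu=(2,1)$, formula (3) gives $\frac43\sinh^3t$. This agrees with $N_g(2,1)=3^{m-1}-1$.

## 3. The circle formula and the n-point function

For $s\in\mathbb R$ put
$$
y(s)=\frac{ue^{us}}{e^u-1},\qquad \tilde b(s)=1+u\Big(s-\frac12\Big)-y(s).
$$
Then $e^{\tilde b}=S\,y\,e^{1-y}$. The function $\tilde b$ is strictly concave, and $\tilde b(0)=\tilde b(1)=-c$. It follows that $b(s)=\max_{j\in\mathbb Z}\tilde b(s+j)$.

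**Proof of (4).** By the last identity,
$$
\max_{\xi\in\mathbb T}\sum_i\mu_ib(s_i-\xi)=\max_{j\in\mathbb Z^n}\Phi(s+j),\qquad\text{where}\quad \Phi(s)=\max_{\xi\in\mathbb R}\sum_i\mu_i\tilde b(s_i-\xi).
$$
The maximum defining $\Phi$ is attained when $\sum_i\mu_iy(s_i-\xi)=d$. Therefore
$$
e^{\Phi(s)}=S^d\prod_i\Big(\frac{d\,w_i}{\mu_i}\Big)^{\mu_i},\qquad w_i=\frac{\mu_ie^{us_i}}{\sum_l\mu_le^{us_l}}.
$$
Let $\mathbf 1=(1,\dots,1)$. The map $s\mapsto w$ identifies $\mathbb R^n/\mathbb R\mathbf 1$ with the open simplex. On the slice $s_n=0$ its Jacobian is given by $ds_1\cdots ds_{n-1}=u^{1-n}dw/\prod_iw_i$.

The inequality $\Phi(s+j)\le\Phi(s)$ is equivalent to
$$
\sum_iw_ie^{uj_i}\ge\exp\Big(t\sum_i\mu_ij_i\Big).\tag{10}
$$
We claim that (10) holds for all $j\in\mathbb Z^n$ exactly when $w\in\mathcal P_\mu(u)$.

If $j$ is the indicator vector of $I$, then (10) says $w_I\ge\rho(\mu_I)$. Conversely, let $w\in\mathcal P_\mu(u)$. After adding a multiple of $\mathbf 1$, we may assume $j\ge0$. Put $I_l=\{i:j_i\ge l\}$ and $\alpha_l=t\mu_{I_l}$, so that $\alpha_l\le u$. Then
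$$
\sum_iw_ie^{uj_i}=1+\sum_{l\ge1}e^{u(l-1)}(e^u-1)w_{I_l}\ \ge\ 1+\sum_{l\ge1}e^{\alpha_1+\dots+\alpha_{l-1}}(e^{\alpha_l}-1)=e^{\sum_l\alpha_l}.
$$
This is (10), and the claim follows.

For $j\notin\mathbb Z\mathbf 1$, equality in (10) defines a null set. So, up to null sets, $\mathcal P_\mu(u)$ is a fundamental domain for the action of $\mathbb Z^n/\mathbb Z\mathbf 1$, and on it the maximum is attained at $j=0$. Hence
$$
\int_{\mathbb T^n}e^{\max_\xi\sum_i\mu_ib(s_i-\xi)}ds=u^{1-n}S^d\int_{\mathcal P_\mu(u)}\prod_i\Big(\frac{d\,w_i}{\mu_i}\Big)^{\mu_i}\frac{dw}{\prod_iw_i}.\tag{11}
$$
By (1) and (3), the right side equals $S(u)A_\mu(u)$. This completes the proof of Theorem 1. ∎

**Proof of Corollary 2.** Assume first that $|x|=1$. Fix $n$ and $\beta>0$, and take the limit
$$
d\to\infty,\qquad \mu/d\to x,\qquad u=\sqrt{\beta/d}.\tag{12}
$$
By (2), $d^{-g}a_g(\mu)\to F_g(x)$ for each $g$. Uniformly on $[0,1]$, we have $b_u(s)/u^2\to\frac1{24}-\frac12(s-\frac12)^2$. So (4) gives, after shifting $\xi$ by $\frac12$,
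$$
\sum_gd^{-g}a_g(\mu)\beta^g\longrightarrow\int_{\mathbb T^n}\exp\Big(\frac\beta{24}-\frac\beta2\min_\xi\sum_ix_i\|s_i-\xi\|^2\Big)ds .
$$
The series on the left have nonnegative coefficients, so they are locally uniformly bounded for $\beta\in\mathbb C$. By Vitali's theorem their coefficients converge to those of the limit. This gives (6).

Next substitute $w_i=\mu_i/d+uv_i$ in (11). The domain of $v$ converges to $Z(x)$, and dominated convergence gives
$$
\sum_gF_g(x)\beta^g=\frac{e^{\beta/24}}{x_1\cdots x_n}\int_{Z(x)}e^{-\beta\sum_iv_i^2/2x_i}\,dv .
$$
Homogeneity now gives (5) and (6) for all $x$. ∎

**Remark: the Liu–Xu recursion is the divergence theorem.** Put $\Theta=|x|^3/24-\sum v_i^2/2x_i$. Formula (5) says that
$$
|x|\,x_1\cdots x_n\,F_g(x)=\int_{Z(x)}\Theta^g/g!\;dv.
$$
The facet of $Z(x)$ indexed by $I\sqcup J=[n]$ is a translate of $Z(x|_I)\times Z(x|_J)$. On it, $\Theta$ is the sum of the corresponding functions for $I$ and $J$. The divergence theorem for the vector field $v\,\Theta^g/g!$ gives
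$$
(2g+n-1)|x|F_g=\frac{|x|^4}{12}F_{g-1}+\frac12\sum_{h}\sum_{\substack{I\sqcup J=[n]\\ I,J\neq\emptyset}}x_I^2\,x_J^2\,F_h(x|_I)F_{g-h}(x|_J).
$$
This is [LX, Proposition 2.1(ii)]. The derivation given here does not use the Witten–Kontsevich theorem.

## 4. A bound in the complex plane

The following lemma will allow us to extract individual coefficients from $A_\mu$.

**Lemma 6.** *For all $z\in\mathbb C$, we have $|A_\mu(z)|\le A_\mu(\operatorname{Re}z)$.*

*Proof.* Let $\mathcal L$ be the set of functions $t\mapsto\int e^{tx}\nu(dx)$, where $\nu$ is a finite positive measure on $\mathbb R$ with compact support. This set is closed under sums, products and multiplication by positive constants. It suffices to show that $t\mapsto A_\mu(td)$ agrees for $t>0$ with a member of $\mathcal L$, since both are entire.

Put $\ell(a)=\int_0^1e^{tas}ds$, which lies in $\mathcal L$, and
$$
\mathcal R_\mu=\{w:\ w_{[n]}=d\,\ell(d),\ \ w_I\ge\mu_I\,\ell(\mu_I)\text{ for all }I\}.
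$$
This is $\mathcal P_\mu(td)$ dilated by $(e^{td}-1)/t$. By (1) and (3), $A_\mu(td)$ is a positive constant times
$$
e^{-t\binom d2}\,t^{1-n}\int_{\mathcal R_\mu}\prod_iw_i^{\mu_i-1}dw.
$$
We show by induction on $n$ that the integral of *any* monomial over $\mathcal R_\mu$ lies in $t^{n-1}\mathcal L$. For $n=1$ the polytope is the single point $d\,\ell(d)$, and the claim is clear.

Let $n\geq 2$, and let $o$ be the point with $o_i=\mu_i\ell(d)$. For $\emptyset\ne I\subsetneq[n]$,
$$
h_I:=o_I-\mu_I\ell(\mu_I)=t\mu_I\int_{\mu_I}^d\int_0^1se^{tas}\,ds\,da\ \in\ t\mathcal L .
$$
In particular $o$ is an interior point of $\mathcal R_\mu$.

Put $J=[n]\setminus I$. The face on which the inequality for $I$ is an equality is
$$
\mathcal R_{\mu|_I}\times e^{t\mu_I}\mathcal R_{\mu|_J}.
$$
Indeed, the inequalities for subsets and supersets of $I$ define this product. They imply the remaining inequalities, by supermodularity and the identity $w_{I'}=w_{I'\cap I}+w_{I'\cup I}-w_I$.

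Cut $\mathcal R_\mu$ into pyramids with apex $o$ over these facets. In the pyramid for $I$, write $w=(1-\theta)o+\theta w'$ with $w'$ in the facet. Then $dw=h_I\theta^{n-2}d\theta\,dw'$, where $dw'$ is the product measure. A monomial in $w$ expands into monomials in $o$ and $w'$ with nonnegative coefficients, and each $o_i$ lies in $\mathcal L$. By induction, the integral over the pyramid lies in
$$
t\cdot t^{|I|-1}\cdot t^{|J|-1}\mathcal L=t^{n-1}\mathcal L.\qquad ∎
$$

## 5. One-variable estimates

Write $\partial=u\,\frac{d}{du}$, so that $\partial\log S=c$. We have
$$
c=\sum_{j\ge1}\frac{2u^2}{u^2+4\pi^2j^2},\qquad \partial c=c+1-S^{-2},\qquad \partial^2c=\partial c+2cS^{-2}.
$$
These identities give
$$
c\asymp\min(u,u^2),\qquad c\le\partial c\le2c,\qquad 0\le\partial^2c\le4c.\tag{13}
$$

Put $h=b+c$. On $[0,1]$ this function is concave, vanishes at both ends and has integral $c$. Hence $0\le h\le2c$. Also $|h'|=u|1-y|\le u^2$, because $y$ ranges over an interval of length $u$ that contains $1$.

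Let $z_k=\int_{\mathbb T}e^{kb}$, and let $f_k=e^{kb}/z_k$ be the associated probability density on $\mathbb T$. The substitution $y=y(s)$ gives
$$
z_k=\frac{(eS)^k(k-1)!}{u\,k^k}\,q_k.\tag{14}
$$
At both points $y_\pm$, the function $ye^{-y}$ takes the value $e^{-c}/(eS)$. Also $\log(y_+/y_-)=u$. Differentiating the definition of $q_k$ therefore gives
$$
r_k=\frac{e^{-kc}}{z_k},\qquad f_k=r_ke^{kh},\qquad \gamma_k:=\partial\log z_k=kc-1+r_k.\tag{15}
$$
For $k=1$ we find $q_1=uSe^{-1-c}$, $r_1=S^{-2}$ and $\gamma_1=\gamma$.

**Lemma 7.** *Let $k\ge1$. Let $s\in[0,1]$ have density $f_k$, and put $\phi_k=\mathbb E\,e^{2\pi is}$. Then:*

1. *$e^{-2kc}\le r_k\le e^{-kc}$, and $1-r_k\asymp\min(1,ku^2)$.*
2. *$\mathbb E\,y(s)=1$, and $\mathbb E\,(kb'(s))^2=ku^2(1-r_k)$.*
3. *$1-|\phi_k|^2\lesssim\min(1,1/(ku^2))$, and $|\phi_k|\gtrsim\min(1,ku^2)$.*

*Proof.* (1) We have $1/r_k=\int e^{kh}$. Use Jensen's inequality and the bound $h\le2c$, and then (13).

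(2) We have $f_k'=kb'f_k=ku(1-y)f_k$ and $f_k(0)=f_k(1)=r_k$. Integrating $f_k'$ gives $\mathbb Ey=1$. Integration by parts gives
$$
\mathbb E(kb')^2=[kb'f_k]_0^1-k\,\mathbb E\,b''=-ku^2r_k+ku^2.
$$

(3) Put $v=\log y(s)$, an affine function of $s$ with slope $u$. Let $\chi(v)=v(1+|v|)$. Integrating $\chi(v)f_k'$ by parts and discarding the boundary term, which has a favourable sign, gives
$$
k\,\mathbb E[(e^v-1)\chi(v)]\le\mathbb E\chi'(v).
$$
Since $|e^v-1|\ge|v|/(1+|v|)$, we obtain
$$
k\,\mathbb Ev^2\le1+2\,\mathbb E|v|\le1+2\sqrt{k\,\mathbb Ev^2}.
$$
Thus $k\,\mathbb Ev^2\le6$, and
$$
1-|\phi_k|^2\le4\pi^2\operatorname{Var}(s)\le\frac{24\pi^2}{ku^2}.
$$
This proves the first bound. It also proves the second when $ku^2\ge C:=48\pi^2$.

Now let $\beta=ku^2\le C$, so that $u\le\sqrt C$. The function $H_u=h/u^2$ extends continuously to $u=0$, with $H_0(s)=s(1-s)/2$. We have
$$
\phi_k=r_k\,\beta\int_0^1e^{2\pi is}\,\Psi_{\beta,u}(s)\,ds,\qquad \Psi_{\beta,u}=\frac{e^{\beta H_u}-1}{\beta}.
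$$
With $\Psi_{0,u}=H_u$, the integral is continuous in $(\beta,u)$ on the compact set $[0,C]\times[0,\sqrt C]$.

The integral never vanishes there. Indeed, $\Psi$ strictly increases and then strictly decreases. So $\Psi-\int\Psi$ changes sign exactly twice on the circle, and has the same sign as some trigonometric polynomial of degree one. Its integral against that polynomial is positive, so its first Fourier coefficient is nonzero.

Since $r_k\gtrsim1$ in this range, compactness gives $|\phi_k|\gtrsim\beta$. ∎

Define
$$
G(u)=c\,\sigma^2,\qquad \Gamma(u)=\sum_i\gamma_{\mu_i},\qquad \mathcal E(u)=S^{-1}\prod_iz_{\mu_i}.
$$
By (15), $\kappa=\Gamma-c=\partial\log\mathcal E$. The next lemma shows that $G$ is comparable to the genus at the saddle point.

**Lemma 8.** *For all $\mu$ and $u$,*
$$
0\le\partial\sigma^2\le3\sigma^2,\qquad G\le\partial G\le5G,\qquad \tfrac12G\le\partial\Gamma\le2G,\qquad \tfrac1{10}G\le\Gamma\le2G.
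$$
*There is an absolute constant $g_0$ such that, whenever $d\ge2$ and $G\ge g_0$,*
$$
\kappa\asymp V\asymp G,\qquad |\partial V|\lesssim G.
$$

*Proof.* Fix $k$, and write $x=kc$ and $r=r_k$. From $r\le e^{-x}$ we get $rx\le1-r$ and $\gamma_k\le\min(x,x^2/2)$. Hence $r\gamma_k\le\frac12x(1-r)$.

By (15),
$$
\partial(1-r)=r(k\,\partial c+\gamma_k),\qquad \partial\gamma_k=k\,\partial c\,(1-r)-r\gamma_k.
$$
So $\partial\gamma_k\ge\frac12x(1-r)>0$. Since $\gamma_k(0+)=0$, it follows that $\gamma_k>0$. Together with (13), this gives
$$
\partial\gamma_k\le2x(1-r),\qquad 0\le\partial(1-r)\le3rx\le3(1-r).
$$
Differentiating once more,
$$
|\partial^2\gamma_k|=\big|k\,\partial^2c\,(1-r)+(k\,\partial c+\gamma_k)\,\partial(1-r)-r\,\partial\gamma_k\big|\le15x(1-r).
$$

Summing over the parts of $\mu$ gives the first three estimates, and also $|\partial^2\Gamma|\le15G$. The fourth estimate follows by integrating $\frac1{10}\partial G\le\partial\Gamma\le2\,\partial G$ from $u=0$.

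For the last assertion, note that $\kappa\le 2G$, $V\le2G$ and $|\partial V|\le15G+4c$ always hold. There are two cases.

- If $\sigma^2\ge20$, then $c\le G/20$. Hence $\kappa\ge G/20$ and $V\ge2G/5$.
- If $\sigma^2<20$, then $c\ge g_0/20$ is large, so every $r_k\le\frac12$. Hence $d<40$ and $c\le G\le20c$. Since $d\geq 2$, the definition of $\kappa$ gives $\kappa\ge c-40$ and $V\ge c-120$.

In both cases the assertion follows, provided $g_0$ is large enough. ∎

## 6. Asymptotics of the generating function

**Proposition 9.** *Uniformly in $\mu$ and $u$, as $G\to\infty$,*
$$
Q_\mu(u)\sim\frac\sigma{\sqrt d}\prod_iq_{\mu_i}(u).
$$
*Equivalently, $A_\mu(u)\sim\nu_d\,u\,\sigma\,\mathcal E(u)$, where $\nu_d=d^{d+1/2}e^{-d}/d!$.*

*Proof.* The two statements are equivalent by (1), (3) and (14). Consider any sequence of pairs $(\mu,u)$ with $G\to\infty$. Passing to subsequences, we may assume that $\sigma$ is bounded or that $\sigma\to\infty$.

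Suppose that $\sigma$ is bounded. Then $c\to\infty$, so $u\to\infty$ and $r_k\to0$ uniformly in $k$. Thus $d$ is bounded and $\sigma^2/d\to1$. From the definitions, $Q_\mu(u)\to1$ and $q_{\mu_i}(u)\to1$. This settles the first case.

From now on assume $\sigma\to\infty$. Then $d\ge\sigma^2\to\infty$, so $\nu_d\to1/\sqrt{2\pi}$. Put $\tau=u\sigma$. By (13),
$$
\tau\gtrsim\sqrt G\to\infty,\qquad \epsilon:=\frac u{c\,\sigma}\asymp\max\Big(\frac1\tau,\frac1\sigma\Big)\to0.
$$
Let $L(s)=\prod_if_{\mu_i}(s_i)$. By (4), we must prove that
$$
\int_{\mathbb T^n}\max_\xi L(s-\xi\mathbf 1)\,ds\sim\frac\tau{\sqrt{2\pi}}.\tag{16}
$$

**Step 1: a change of measure.** Let $s$ be random with density $L$. Define a random probability density on $\mathbb T$ by
$$
p(\xi)=\frac{L(s-\xi\mathbf 1)}{\bar L(s)},\qquad \bar L(s)=\int_{\mathbb T}L(s-\xi\mathbf 1)\,d\xi.
$$
The left side of (16) is $\int\bar L\cdot\max p\;ds$. Since $\max p$ is invariant under diagonal translations of $s$, we may replace $\bar L$ by $L$. So the left side of (16) equals $\mathbb E\max p$.

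The substitution $s\mapsto s+\xi\mathbf 1$ also shows that, for every measurable $\psi\ge0$,
$$
\mathbb E\int_{\mathbb T}p(\xi)\,\psi(s-\xi\mathbf 1)\,d\xi=\mathbb E\,\psi(s).\tag{17}
$$

Take representatives $s_i\in[0,1)$, and put
$$
\Delta(s)=-\sum_i\mu_ib'(s_i)=u\sum_i\mu_i\big(y(s_i)-1\big).
$$
By Lemma 7(2), $\mathbb E\Delta^2=\tau^2$. The function $p$ is Lipschitz, and $p'(\xi)=p(\xi)\Delta(s-\xi\mathbf 1)$ almost everywhere.

Rescale by setting $\hat p(\alpha)=\tau^{-1}p(\alpha/\tau)$. This is a probability density on $\mathbb R/\tau\mathbb Z$. Our goal is now to show that $\mathbb E\max\hat p\to1/\sqrt{2\pi}$.

By (17), the random variable $\mathcal J=\int(\hat p')^2/\hat p$ has $\mathbb E\mathcal J=1$. The Cauchy–Schwarz inequality gives
$$
\Big|\sqrt{\hat p(\alpha)}-\sqrt{\hat p(\alpha')}\Big|\le\tfrac12\sqrt{\mathcal J\,|\alpha-\alpha'|}.\tag{18}
$$
It also gives, for every arc $I$ of length at least $1$,
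$$
\max_I\hat p\le\int_I\hat p+\int_I|\hat p'|\le\int_I\hat p+\Big(\mathcal J\int_I\hat p\Big)^{1/2}.\tag{19}
$$
In particular $\max\hat p\le1+\sqrt{\mathcal J}$, so $\max\hat p$ is bounded in $L^2$.

**Step 2: tightness.** Define
$$
T(s)=\sum_j\mu_j\frac{\overline{\phi_{\mu_j}}}{|\phi_{\mu_j}|}\,e^{2\pi is_j},\qquad T_0=\mathbb ET=\sum_j\mu_j|\phi_{\mu_j}|.
$$
By Lemma 7,
$$
T_0\gtrsim\sigma^2,\qquad \mathbb E|T-T_0|^2\lesssim\sum_j\mu_j^2\min\Big(1,\frac1{\mu_ju^2}\Big)\asymp\frac{\sigma^2}{u^2}.
$$
Since $T(s-\xi\mathbf 1)=e^{-2\pi i\xi}T(s)$, we have
$$
T_0\,|e^{2\pi i\xi}-1|\le|T(s)-T_0|+|T(s-\xi\mathbf 1)-T_0|.
$$
Square this, integrate against $p$, and apply (17). The result is
$$
\mathbb E\int p(\xi)\,|e^{2\pi i\xi}-1|^2d\xi\le\frac{4\,\mathbb E|T-T_0|^2}{T_0^2}\lesssim\tau^{-2}.
$$
Hence $\mathbb E\int_{-\tau/2}^{\tau/2}\alpha^2\hat p(\alpha)\,d\alpha\lesssim1$. Combining this with (19), we get for fixed $R\ge1$ and large $\tau$
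$$
\mathbb E\int_{R\le|\alpha|\le\tau/2}\hat p\lesssim R^{-2},\qquad \mathbb E\max_{R\le|\alpha|\le\tau/2}\hat p\lesssim R^{-1}.\tag{20}
$$

**Step 3: the local shape.** Put $D=\Delta(s)/\tau$, so that $\mathbb ED^2=1$. We claim that for each fixed $\alpha$,
$$
\log\frac{\hat p(\alpha)}{\hat p(0)}-\Big(\alpha D-\frac{\alpha^2}2\Big)\to0\quad\text{in probability.}\tag{21}
$$

We may assume $\alpha\neq 0$. Put $\xi=\alpha/\tau$ and $\delta=e^{-u\xi}-1+u\xi$. Since $u\xi=\alpha/\sigma\to0$, we have $\delta\sim\alpha^2/(2\sigma^2)$.

The function $\omega=b-\tilde b$ on $\mathbb R$ vanishes on $[0,1]$. For $0\le x\le1$ it satisfies
$$
\omega(-x)=u(1-e^{-ux}),\qquad \omega(1+x)=u(e^{ux}-1).
$$
Using $\tilde b(s-\xi)-\tilde b(s)=u\xi(y(s)-1)-\delta y(s)$, we obtain the exact identity
$$
\log\frac{p(\xi)}{p(0)}=\xi\Delta-\delta\Big(d+\frac\Delta u\Big)+\Omega,\qquad \Omega=\sum_i\mu_i\,\omega(s_i-\xi).\tag{22}
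$$
Here $\xi\Delta=\alpha D$. Also $\delta\Delta/u=\delta\sigma D$, which tends to $0$ in probability. It remains to estimate $\Omega$.

Put $\vartheta=|\alpha|\epsilon$, so that $\vartheta\to0$ and $u^2|\xi|=\vartheta c$. On $[0,1]$, the function $s\mapsto\omega(s-\xi)$ has the following properties:

- it is nonnegative, with integral exactly $\delta$;
- it is eventually bounded by $2\vartheta c$;
- it is supported within distance $|\xi|$ of an endpoint.

On its support, $0\le h\le\vartheta c$, because $|h'|\le u^2$. Thus $r_k\le f_k\le r_ke^{\vartheta kc}$ there. For $\vartheta\le\frac12$ and $x=kc$, Lemma 7(1) gives
$$
x\,r_ke^{\vartheta x}\le xe^{-x/2}\le1-e^{-x}\le1-r_k.
$$
Using this and $e^{\vartheta x}-1\le\vartheta xe^{\vartheta x}$, we find
$$
0\le\mathbb E\Omega-\delta\sum_i\mu_ir_{\mu_i}\le\vartheta\,\delta\sigma^2,
$$
$$
\operatorname{Var}\Omega\le2\vartheta c\,\delta\sum_i\mu_i^2\,r_{\mu_i}e^{\vartheta\mu_ic}\le2\vartheta\,\delta\sigma^2 .
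$$
Both upper bounds tend to $0$. Since $\sum_i\mu_ir_{\mu_i}=d-\sigma^2$, it follows that $\Omega-\delta d\to-\alpha^2/2$ in probability. With (22), this proves (21).

**Step 4: conclusion.** Regard $\hat p$ as a periodic function on $\mathbb R$. By (18) and (19), the laws of $(\hat p,D)$ are tight in $C(\mathbb R)\times\mathbb R$, where $C(\mathbb R)$ carries the topology of locally uniform convergence. Let $(p_\infty,D_\infty)$ be any subsequential limit.

By (21) and continuity, almost surely $p_\infty(\alpha)=p_\infty(0)e^{\alpha D_\infty-\alpha^2/2}$ for all $\alpha$. By (20), $\int_{\mathbb R}p_\infty=1$ almost surely. So $p_\infty$ is a Gaussian density of variance $1$, and its maximum is $1/\sqrt{2\pi}$.

Since $\max\hat p$ is bounded in $L^2$, along the subsequence we have
$$
\mathbb E\max_{|\alpha|\le R}\hat p\to\mathbb E\max_{|\alpha|\le R}p_\infty.
$$
Let $R\to\infty$ and use the second bound in (20). This gives $\mathbb E\max\hat p\to1/\sqrt{2\pi}$, which is (16). ∎

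## 7. Extracting the genus

**Proof of Theorem 3.** By Lemma 8, $G$ increases from $0$ to $\infty$, and $\kappa\le2G$. In the range $G\ge g_0$, the function $\kappa$ is strictly increasing and comparable to $G$. So for $g>g_0$ the equation $\kappa(u)=2g$ has exactly one solution, and there $G\asymp V\asymp g$.

Take any sequence of pairs $(g,\mu)$ with $g\to\infty$ and $d\geq 2$. Let $\mathbf k$ be the random even integer with
$$
\mathbb P(\mathbf k=2j)=\frac{a_j(\mu)\,u^{2j}}{A_\mu(u)}.
$$

*Central limit theorem.* Fix $\alpha\in\mathbb R$ and put $\theta=\alpha/\sqrt V$. By Lemma 8, replacing $u$ by $ue^\theta$ changes $G$ and $u\sigma$ by factors $1+o(1)$. Proposition 9 and Taylor's formula then give
$$
\mathbb E\,e^{\theta(\mathbf k-2g)}=e^{-2g\theta}\frac{A_\mu(ue^\theta)}{A_\mu(u)}\sim e^{-2g\theta}\frac{\mathcal E(ue^\theta)}{\mathcal E(u)}=\exp\Big(\frac{V\theta^2}2+O(g|\theta|^3)\Big)\to e^{\alpha^2/2}.
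$$
Hence $(\mathbf k-2g)/\sqrt V$ converges in law to a standard Gaussian, and its characteristic function converges pointwise.

*Local limit theorem.* Fourier inversion gives
$$
\mathbb P(\mathbf k=2g)=\frac1\pi\int_{-\pi/2}^{\pi/2}e^{-2ig\theta}\,\frac{A_\mu(ue^{i\theta})}{A_\mu(u)}\,d\theta.\tag{23}
$$
By Lemma 6, the modulus of the integrand is at most $A_\mu(u\cos\theta)/A_\mu(u)$.

On the interval $[u\cos1,u]$, Lemma 8 gives $\kappa\asymp G\asymp g$. So for $|\theta|\le1$, Proposition 9 yields
$$
\frac{A_\mu(u\cos\theta)}{A_\mu(u)}\lesssim\exp\Big(-\int_{u\cos\theta}^u\kappa(v)\frac{dv}v\Big)\le e^{-c_1g\theta^2},
$$
with an absolute constant $c_1>0$. Since $A_\mu$ is nondecreasing on $[0,\infty)$, the same bound holds for $1\le|\theta|\le\pi/2$ with a smaller $c_1$.

Substituting $\theta=\alpha/\sqrt V$ in (23) and applying dominated convergence, we get $\mathbb P(\mathbf k=2g)\sim\sqrt{2/(\pi V)}$.

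Finally, $N_g(\mu)t^m/m!=\mathcal N_\mu(t)\,\mathbb P(\mathbf k=2g)$ with $t=u/d$. Inserting (3) and Proposition 9 gives the stated formula. The sequence $(g,\mu)$ was arbitrary, so the estimate is uniform. ∎

We record the equivalent form
$$
a_g(\mu)\sim\nu_d\sqrt{\frac2{\pi V}}\ u\sigma\cdot u^{-2g}\,\mathcal E(u).\tag{24}
$$

**Proof of Corollary 4.** Take $\mu=1^d$. Then
$$
\Gamma=d\,\gamma,\qquad \sigma^2=d(1-S^{-2}),\qquad z_1=S^2e^{-c}.
$$
Let $u$ solve $\Gamma(u)=2g$, as in the statement, and let $u_1$ solve $\kappa(u_1)=2g$. Put $c_*=c(u_1)$, so that $\Gamma(u_1)=2g+c_*$.

By Lemma 8, $u<u_1$, and $\partial\Gamma\asymp V\asymp G\asymp g$ on $[u,u_1]$. Hence $\log(u_1/u)\lesssim c_*/g$.

Moreover $c_*^2/g\to0$. This is clear when $c_*\le1$. When $c_*>1$, we have $g\asymp G(u_1)\asymp c_*d$, so $c_*^2/g\asymp g/d^2\to0$.

As a function of $\log v$, the expression $\log(v^{-2g}\mathcal E(v))$ is stationary at $v=u_1$ and has second derivative $V$. Its values at $u$ and $u_1$ therefore differ by $O(c_*^2/g)=o(1)$. By Lemma 8, the other factors in (24) change by $1+o(1)$.

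So (24) also holds at $u$, where $V\sim d\,u\gamma'(u)$. Now (1) and Stirling's formula give the stated expression. ∎

**Proof of Corollary 5.** Fix $g>g_0$, $n$ and $x$, and take the limit (12). Locally uniformly in $\beta>0$, and together with their derivatives,
$$
r_{\mu_i}\to\frac1{\zeta(\beta x_i)},\qquad \mathcal E\to e^{-\beta/12}\prod_i\zeta(\beta x_i),\qquad \kappa\to K(\beta).
$$
Consequently
$$
V\to2\beta K'(\beta),\qquad u^2\sigma^2\to\beta\,\eta(\beta),\qquad G\to\beta\,\eta(\beta)/12.
$$
The inequalities of Lemma 8 pass to the limit. So $K(\beta)=2g$ has a unique root, the root is simple, and the rescaled roots of $\kappa=2g$ converge to it.

We also have $d^{-g}a_g(\mu)\to F_g(x)$ and $\nu_d\to1/\sqrt{2\pi}$. The relative error in (24) is bounded by a function of $g$ alone that tends to $0$, so the same bound holds in the limit. The limit of (24), divided by $d^g$, is the stated formula. ∎
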